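\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Coex}{\mathrm{Coex}}

\newtheorem*{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Competing infections on $\Z^2$]{Two first passage infections of different speeds cannot coexist on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two infections, started from two vertices of a lattice, compete for space, each spreading as in first passage percolation. For exponential passage times, H\"aggstr\"om and Pemantle conjectured that both can grow forever only if their rates are equal, and they proved this outside an unspecified countable set of ratios. We prove the conjecture on $\Z^2$. More generally, we show that if the two passage time distributions have densities and a finite exponential moment, and one is strictly faster than the other, then almost surely one of the two infections reaches only finitely many vertices. No regularity of the limit shape is used.
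\end{abstract}

\maketitle

\section{Introduction}

First passage percolation (FPP) can be read either as a random metric on a graph or as the spread of an infection. This paper is about what happens when two infections share the same graph. General background can be found in \cite{ADH}.

The model is as follows. Fix two probability measures $\nu_1,\nu_2$ on $(0,\infty)$ and a vertex $o'\neq 0$ of $\Z^2$. Independently for each edge $e$, draw a pair of weights $\omega_1(e),\omega_2(e)$ with marginal laws $\nu_1,\nu_2$. At time zero, the vertex $0$ is infected by type $1$ and $o'$ by type $2$. A vertex $x$ infected by type $i$ at time $t$ passes that type to each neighbor $y$ at time $t+\omega_i(\{x,y\})$, unless $y$ is already infected. A vertex never changes type. An edge can only be used by the first type that reaches it, so the law of the process does not depend on how $\omega_1(e)$ and $\omega_2(e)$ are coupled. We say that there is \emph{coexistence} if both types infect infinitely many vertices. When $\nu_i$ is exponential with rate $\lambda_i$, this is the \emph{two-type Richardson model}.

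H\"aggstr\"om and Pemantle \cite{HP1} introduced this model in connection with infinite geodesics. They showed that coexistence has positive probability on $\Z^2$ when $\lambda_1=\lambda_2$, a result extended to $\Z^d$ and to other distributions by Garet and Marchand \cite{GM1} and by Hoffman \cite{Ho}. They conjectured that coexistence is impossible when $\lambda_1\neq\lambda_2$. In \cite{HP2} they proved this on $\Z^d$ for all but countably many values of $\lambda_2/\lambda_1$, by an argument which does not apply to any given value. Garet and Marchand \cite{GM2} showed that if the slower type survives, then the faster one occupies a very thin set. Ahlberg, Deijfen and Hoffman \cite{ADHo} proved the conjecture in the half-plane.

Like Furstenberg's question on bi-infinite geodesics, this problem is sensitive to the geometry of the graph. Benjamini and Tessera \cite{BT} proved that bi-infinite geodesics exist under a negative curvature assumption, whereas a recent preprint \cite{O1} rules them out on $\Z^2$. Similarly, on a regular tree each type can seize a branch, whatever the speeds. See \cite{CS} for coexistence in a related model on hyperbolic graphs.

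Here is why the flat case is delicate. If the fast type ever gets far enough ahead, it surrounds the slow one. But where two slow fronts meet at an angle, their junction moves faster than either front, like the crossing point of closing scissors. The fast type could conceivably spend all of its extra speed in keeping up with such a junction. If the junction zigzags on some intermediate scale, then none of this is visible in the shape theorem. Our main task is to exclude this scenario.

\begin{defn}
Let $F_i:\R\to(0,\infty)$ be the non-decreasing function which maps the standard Gaussian measure to $\nu_i$ (it is unique up to countably many values). We say that $\nu_2$ is \emph{strictly faster} than $\nu_1$ if $F_2<F_1$ almost everywhere.
\end{defn}

For example, this holds if $\nu_2$ is the image of $\nu_1$ under $t\mapsto t/\lambda$ with $\lambda>1$.

\begin{thm}\label{thm:main}
Let $\nu_1$ and $\nu_2$ be absolutely continuous, with $\int e^{ct}\,d\nu_1(t)<\infty$ for some $c>0$. If $\nu_2$ is strictly faster than $\nu_1$, then coexistence on $\Z^2$ has probability zero.
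\end{thm}

Together with \cite{HP1}, this settles the conjecture in the plane.

\begin{cor}
In the two-type Richardson model on $\Z^2$, coexistence has positive probability if and only if $\lambda_1=\lambda_2$.
\end{cor}

By a theorem of Deijfen and H\"aggstr\"om \cite{DH}, the corollary holds for every finite initial configuration in which neither type already encloses the other.

Strict convexity of the planar limit shape for exponential weights was recently obtained in the preprint \cite{O2}. We do not use it: our argument allows the limit shape to have both flat pieces and corners.

The proof has two steps. First, on the coexistence event the fast type occupies a thin set. We can therefore speed it up slightly while barely changing the law of the process, so that at distance $R$ it is at least $R^{1/10}$ ahead of the slow type. Small shifts of the weights have been used in FPP before, for instance in \cite{Ch,DEP}; ours is applied only where the fast type goes. Second, we show that this small advantage is enough for the fast type to win. The reason is a regularity property of interfaces in the tree of geodesics (Lemma \ref{lem:key}): most short pieces of an interface are nearly as efficient as geodesics. Both steps use planarity, and we do not resolve the conjecture for $d\geq3$.

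\section{Preliminary lemmas}

Let $\xi=(\xi_e)$ be independent standard Gaussian variables, and take $\omega_i(e)=F_i(\xi_e)$. Thus $\omega_2<\omega_1$ almost surely. We call type $1$ \emph{slow} and type $2$ \emph{fast}. Let $T$ be the metric defined by the slow weights $\omega_1$. The word geodesic always refers to $T$, and geodesics are almost surely unique. Put
\[
g(x)=T(0,x),\qquad D(x,y)=g(x)+T(x,y)-g(y).
\]
We call $D(x,y)$ the \emph{defect}. It vanishes when $x$ is on the geodesic from $0$ to $y$, and it satisfies
\[
0\leq D(x,y)\leq 2T(x,y),\qquad D(x,z)\leq D(x,y)+D(y,z).
\]
Let $h(x,y)\geq 0$ be the sum of $\omega_1-\omega_2$ along the geodesic from $x$ to $y$.

We write $|\cdot|$ for the Euclidean norm and $B(r)$ for the Euclidean ball of radius $r$ about $0$. Constants $c,C>0$ depend only on $\nu_1,\nu_2$ and may change from line to line. Thresholds hidden in the word ``large'' may also depend on $\xi$ and on $o'$.

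The only results on FPP that we need are the bounds of Kesten and Alexander.

\begin{thmm}[\cite{Ke,Al}]
If $\nu_1(\{0\})=0$ and $\nu_1$ has a finite exponential moment, then there is a norm $\|\cdot\|$ on $\R^2$ such that for all $x\in\Z^2\setminus\{0\}$ and $u\geq0$,
\[
\|x\|\leq \E g(x)\leq\|x\|+C|x|^{1/2}\log(2|x|),
\]
\[
P\bigl(|g(x)-\E g(x)|\geq u|x|^{1/2}\bigr)\leq Ce^{-cu}.
\]
\end{thmm}

(Kesten states the second bound for $u\leq c|x|$. For larger $u$, apply Chernoff's bound to a fixed shortest lattice path.) We fix $\alpha,\beta>0$ with $\alpha|x|\leq\|x\|\leq\beta|x|$.

The next lemma is a standard path count; compare \cite[Section 2]{BT}.

\begin{lem}\label{lem:paths}
Suppose that edges are independently declared bad, each with probability at most $10^{-3}$. The probability that some self-avoiding path of $n$ edges from a given vertex has at least $n/2$ bad edges is at most $3^{-n}$.
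\end{lem}
\begin{proof}
It is at most $4^n2^n10^{-3n/2}$.
\end{proof}

\begin{lem}\label{lem:good}
There is $\kappa>0$ such that almost surely, for all large $R$ and all vertices $x,y\in B(R^2)$,
\begin{equation}\label{eq:T}
\bigl|T(x,y)-\|x-y\|\bigr|\leq \max\bigl(|x-y|,R^{1/100}\bigr)^{3/5},
\end{equation}
\begin{equation}\label{eq:h}
h(x,y)\geq\kappa\|x-y\|\quad\text{if }|x-y|\geq R^{1/100}.
\end{equation}
Moreover, if $|y|$ is large, then every point $z$ of the geodesic from $0$ to $y$ satisfies
\begin{equation}\label{eq:geo}
\|z\|+\|y-z\|\leq\|y\|+C|y|^{3/5}.
\end{equation}
\end{lem}
\begin{proof}
For a given pair, (\ref{eq:T}) fails with probability at most $C\exp(-cR^{1/1000})$. The same bound holds for (\ref{eq:h}), by Lemma \ref{lem:paths} applied to the edges where $\omega_1-\omega_2$ is below a small constant. There are only polynomially many pairs, so the Borel--Cantelli lemma applies. In particular $|g(z)-\|z\||\leq|z|^{3/5}$ for large $|z|$. Hence the geodesic from $0$ to $y$ stays in $B(C|y|)$, and (\ref{eq:geo}) follows from (\ref{eq:T}) with $R=|y|$.
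\end{proof}

We may assume $\kappa\leq\min(1,1/\alpha)$. From now on $\xi$ satisfies the conclusions of Lemma \ref{lem:good}.

Besides the competition itself, we consider \emph{accelerated competitions}, obtained by lowering finitely many of the weights $\omega_2(e)$ while leaving $\omega_1$ unchanged (ties, if any, are broken arbitrarily). The original competition is one of them. Given an accelerated competition, let $f(x)$ be the time at which $x$ is infected, and define the \emph{lead} at $x$ by
\[
\Lambda(x)=g(x)-f(x).
\]
Both types move at least as quickly as the slow one, so $f(y)\leq f(x)+T(x,y)$ for all $x,y$. In particular $\Lambda\geq0$. If $x$ is slow, then $f(x)$ is the $\omega_1$-length of a path from $0$ to $x$, so $\Lambda(x)=0$. Thus \emph{every vertex with positive lead is fast}.

In the original competition the converse holds almost surely. Indeed, a self-avoiding path from $0$ to $x$ and one from $o'$ to $x$ have different edge sets, so the $\omega_1$-length of the first almost surely differs from the $\omega_2$-length of the second.

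The next two lemmas hold for every accelerated competition, with thresholds that do not depend on the acceleration.

\begin{lem}\label{lem:lead}
If $\Lambda(x)>D(x,y)$, then $\Lambda(y)\geq\Lambda(x)-D(x,y)+h(x,y)$.
\end{lem}
\begin{proof}
For a vertex $z$ on the geodesic from $x$ to $y$, we have $f(z)\leq f(x)+T(x,z)$ and
\[
g(z)\geq g(y)-T(z,y)=g(x)+T(x,z)-D(x,y).
\]
Hence $\Lambda(z)>0$, and the whole geodesic is fast. It follows that
\[
f(y)\leq f(x)+T(x,y)-h(x,y),
\]
which is the claim.
\end{proof}

We now show that a sufficiently large lead ends the competition, and deduce that the fast set is thin if the slow type survives. Statements of this kind are due to H\"aggstr\"om and Pemantle \cite{HP2} and to Garet and Marchand \cite{GM2}. We prove the versions that we need.

\begin{lem}\label{lem:escape}
If $|x|$ is large and $\Lambda(x)\geq|x|^{2/3}$, then only finitely many vertices are slow.
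\end{lem}
\begin{proof}
Let $\mathcal A=\{u:\Lambda(u)\geq\kappa\|u\|/4\}$. By (\ref{eq:T}), $D(x,2x)\leq C|x|^{3/5}$. So Lemma \ref{lem:lead} and (\ref{eq:h}) show that $u_0=2x$ belongs to $\mathcal A$.

Put $\delta=\kappa/100$. Suppose that $u\in\mathcal A$, that $|u|$ is large, and that $\|v-2u\|\leq\delta\|u\|$. Then $D(u,v)\leq3\delta\|u\|<\Lambda(u)$ by (\ref{eq:T}). Therefore
\[
\Lambda(v)\geq h(u,v)\geq\kappa(1-\delta)\|u\|\geq\kappa\|v\|/4,
\]
that is, $v\in\mathcal A$.

Now let $y$ be a vertex with $2^k\|u_0\|\leq\|y\|\leq2^{k+1}\|u_0\|$. Join $u_0$ to $2^{-k}y$ by a $C\|u_0\|$-Lipschitz curve $w:[0,1]\to\{z:\|z\|\geq\|u_0\|\}$, and let $u_i$ be a vertex nearest to $2^iw(i/k)$. Then $u_k=y$ and
\[
\|u_{i+1}-2u_i\|\leq C\|u_i\|/k+C.
\]
If $k$ is large, this is at most $\delta\|u_i\|$ for all $i$. So $y\in\mathcal A$, and $y$ is fast.
\end{proof}

\begin{lem}\label{lem:thin}
Almost surely, if infinitely many vertices are slow in the original competition, then $B(R)$ contains at most $CR^{5/3}$ fast vertices for all large $R$.
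\end{lem}
\begin{proof}
By Lemma \ref{lem:escape}, $\Lambda(x)<|x|^{2/3}$ for large $|x|$. Let $r$ be large, put $\rho=r^{2/3}$, and let $u,v$ be fast vertices with $\|u\|,\|v\|\in[r,r+\rho]$. We show that the angle between $u$ and $v$ is at most $C\rho/r$. This gives $|u-v|\leq C\rho$, so the shell contains at most $C\rho^2$ fast vertices, and the lemma follows by summing over shells.

Let $\Gamma$ be the union of the infection paths from $o'$ to $u$ and to $v$. Its vertices $x$ are fast and satisfy $f(x)\leq r+2\rho$. Hence $\|x\|\leq r+C_1\rho$ on $\Gamma$, for a constant $C_1$. Extend $\Gamma$ by the outward radial half-lines from $u$ and from $v$.

Fix a large constant $K$, and then a much larger constant $K'$. Suppose that the angle between $u$ and $v$ exceeds $K'\rho/r$. On each of the two half-lines from $0$ bisecting the angles between $u$ and $v$, take the point of norm $r+K\rho$, and let $y_1,y_2$ be vertices nearest to these two points. Let $\Sigma$ consist of the geodesics from $0$ to $y_1$ and to $y_2$, extended by outward radial half-lines. The ends of $\Sigma$ alternate at infinity with those of the extension of $\Gamma$, so the two curves meet.

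The half-lines in $\Sigma$ miss the extension of $\Gamma$, since $K>C_1$. By (\ref{eq:geo}), every point of norm at least $r$ on the geodesic to $y_i$ lies within $\|\cdot\|$-distance $2K\rho$ of $y_i$. By the choice of $K'$, it is not on the half-lines from $u$ and $v$. So the geodesic to some $y_i$ contains a vertex $z$ of $\Gamma$. Then $\Lambda(z)>0=D(z,y_i)$, and Lemma \ref{lem:lead} gives
\[
\Lambda(y_i)\geq\kappa\|y_i-z\|\geq\kappa K\rho/2>|y_i|^{2/3},
\]
a contradiction.
\end{proof}

Finally we describe the acceleration that we shall use. Say that an edge is \emph{activated} by the first of its endpoints to be infected. Fix a set of edges $E_1$, none of them incident to $0$ or $o'$, an integer $N$, and $\eps>0$. Run the competition, and define a variable $\tilde\xi_e$ at the moment when $e$ is activated. If $e\in E_1$, if $e$ is activated by a fast vertex, and if fewer than $N$ edges have been shifted so far, then \emph{shift} $e$ by setting $\tilde\xi_e=\xi_e-\eps$. Otherwise set $\tilde\xi_e=\xi_e$. The type $i$ that activates $e$ uses the weight $F_i(\tilde\xi_e)$. Edges activated simultaneously are treated in a fixed order.

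The resulting process has two descriptions. It is the ordinary competition in the environment $\tilde\xi$. Since the slow type never uses a shifted edge, it is also an accelerated competition in the environment $\xi$.

\begin{lem}\label{lem:shift}
The laws of $\xi$ and $\tilde\xi$ are at total variation distance at most $\eps\sqrt N/2$.
\end{lem}
\begin{proof}
List the values $\tilde\xi_e$ in order of activation. Every edge eventually appears. The earlier values determine which edge comes next and whether it is shifted. Given these values, the next one is Gaussian with variance $1$ and mean $0$ or $-\eps$, and the second case occurs at most $N$ times. By the chain rule, the list has relative entropy at most $N\eps^2/2$ with respect to an i.i.d.\ standard Gaussian sequence. The environment is recovered from the list by a map which does not depend on $\eps$, so Pinsker's inequality concludes the proof.
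\end{proof}

\section{Proof of Theorem \ref{thm:main}}

The geodesics from $0$ form a spanning tree $\mathcal T$ of $\Z^2$. Fix a face of the lattice having $o'$ as a corner. Since $\mathcal T$ has no cycle, there is an infinite self-avoiding dual path $I$ which starts from this face and crosses no edge of $\mathcal T$. We call $I$ the \emph{interface}. Let $e_1,e_2,\dots$ be the edges that it crosses, and let $x_i$ be the midpoint of $e_i$, so that $|x_{i+1}-x_i|\leq1$. Let $Z_i$ be the cycle formed by $e_i$ and the path in $\mathcal T$ between its endpoints. The path $I$ crosses $Z_i$ exactly once and goes to infinity. Hence
\begin{equation}\label{eq:inside}
\text{the starting face and the points $x_j$, $j<i$, lie inside $Z_i$.}
\end{equation}

Mark one endpoint of each $e_i$, arbitrarily for the moment. When $T,g,D,h$ or $\Lambda$ is evaluated at $x_i$, we mean its value at the marked endpoint. The thresholds below do not depend on the marks.

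For large $R$, let $a_R$ be the first index with $|x_{a_R}|\geq2R$, and let $b_R$ be the first later index with $|x_{b_R}-x_{a_R}|\geq R/20-1$. Thus $R\leq|x_i|\leq3R$ for $i\in[a_R,b_R]$. Put $c_1=\alpha/(2\beta)$.

\begin{defn}
Let $R^{1/20}\leq S\leq R/20$ and $0<\eta<1$. An interval $[a,b]\subset[a_R,b_R]$ is an \emph{$(S,\eta)$-arc} if $|x_b-x_a|\geq c_1S$ and, for all $i\in[a,b]$,
\[
|x_i-x_a|\leq S,\qquad D(x_i,x_b)\leq\eta S.
\]
\end{defn}

\begin{lem}\label{lem:top}
There is a constant $M$ such that, for every $\eta$ and all large $R$, the interval $[a_R,b_R]$ is an $(R/20,\eta)$-arc, and $Z_i\subset B(MR)$ for all $i\in[a_R,b_R]$.
\end{lem}
\begin{proof}
By (\ref{eq:geo}), $Z_i$ lies in the convex set
\[
\{z:\|z\|+\|x_i-z\|\leq\|x_i\|+CR^{3/5}\}.
\]
This gives the second statement. By (\ref{eq:inside}), the same set contains $x_j$ for $j<i$, so $D(x_j,x_i)\leq CR^{3/5}$ by (\ref{eq:T}).
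\end{proof}

Given an $(S,\eta)$-arc $[a,b]$, we subdivide it at scale $s=S^{7/10}$. Set $y_0=x_a$. Let $y_{l+1}$ be the first of the points $x_i$, $i\leq b$, after $y_l$ with $|x_i-y_l|\geq s-1$, or $x_b$ if there is none. Stop upon reaching $y_k=x_b$. Every step has length at most $s$, and all but the last have length at least $s-1$. In particular
\begin{equation}\label{eq:k}
ks\geq c_1S.
\end{equation}
Write $D_l=D(y_l,y_{l+1})$. The following lemma, which transfers smallness of the defect from scale $S$ to scale $s$, is the heart of the proof.

\begin{lem}\label{lem:key}
There is a constant $C_0$ such that, for every $\eta$ and all large $R$, every $(S,\eta)$-arc satisfies
\[
\sum_{l=0}^{k-1}D_l\leq C_0\sqrt\eta\,ks.
\]
\end{lem}
\begin{proof}
Put $\delta=S^{3/5}$. Take a disc centered at $x_a$, of radius between $10S$ and $11S$, whose boundary circle $\mathcal C$ contains no vertex and is tangent to no edge. The origin lies outside this disc. For vertices within distance $1$ of the disc, the error in (\ref{eq:T}) is at most $C\delta$.

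\smallskip
\noindent\emph{Step 1: an increasing family of arcs of $\mathcal C$.}
For $i\in[a,b]$, follow $\mathcal T$ towards $0$ from each endpoint of $e_i$, and stop upon first reaching $\mathcal C$. Let $K_i$ be the union of these two paths and $e_i$. Call the two stopping points the \emph{exits} of $i$.

If the two paths meet, say that $i$ is \emph{merged}. In this case the exits coincide and $Z_i\subset K_i$, and we put $A_i=\emptyset$. Otherwise $K_i$ cuts the open disc into two components. The interface crosses $K_i$ only at $x_i$, from a component $U_i$ to the other component $V_i$. Thus $x_j\in U_i$ for $a\leq j<i$, and $x_j\in V_i$ for $i<j\leq b$. We put $A_i=\overline{U_i}\cap\mathcal C$. This is a closed arc whose endpoints are the exits of $i$.

We claim that
\begin{equation}\label{eq:nested}
A_i\subset A_j\qquad\text{for } i<j.
\end{equation}
Note that a path in $\mathcal T$ towards $0$ which meets $K_j$ follows it from then on, up to an exit. If $j$ is merged, then $x_i$ lies inside $Z_j$ while $0$ lies outside. So both paths from $e_i$ meet $Z_j$ before leaving the disc, and $i$ is merged too. If neither index is merged, then $K_i\subset\overline{U_j}$. The connected set $V_j$ therefore misses $K_i$. It contains the points of $I$ just after $x_j$, which lie in $V_i$. Hence $V_j\subset V_i$, and (\ref{eq:nested}) follows.

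\smallskip
\noindent\emph{Step 2: some inequalities.}
Let $w$ be an exit of $i$. By (\ref{eq:T}), the part of $K_i$ between $x_i$ and $w$ lies in the convex set
\[
L(x_i,w)=\{z:\|x_i-z\|+\|z-w\|\leq\|x_i-w\|+C\delta\}.
\]
Let $w'$ be the last vertex before $w$ on this path. Then
\[
g(x_i)\geq g(w')+T(w',x_i)-C\delta,\qquad g(x_j)\leq g(w')+T(w',x_j).
\]
Hence, for all $j\in[a,b]$,
\begin{equation}\label{eq:exit}
g(x_j)-g(x_i)\leq\|x_j-w\|-\|x_i-w\|+C\delta.
\end{equation}

Now fix $i<j$ in $[a,b]$, and write $x=x_i$, $y=x_j$. For $z\in\mathcal C$, put
\[
\psi(z)=\|y-z\|-\|x-z\|.
\]
Let the line through $x$ and $y$ meet $\mathcal C$ at $z^-$ and $z^+$, in the order $z^-,x,y,z^+$. The function $\psi$ is non-increasing along each of the two arcs from $z^-$ to $z^+$. Indeed, if $z$ precedes $z'$ on such an arc, then the segments $[z,y]$ and $[z',x]$ meet, so the triangle inequality gives
\[
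\|y-z\|+\|x-z'\|\geq\|x-z\|+\|y-z'\|.
\]
We shall also use that
\begin{equation}\label{eq:near}
\psi(z)\geq\|y-x\|-C\sqrt\eta\,|y-x|\qquad\text{if }|z-z^-|\leq\sqrt\eta\,S.
\end{equation}
To see this, note that $y-x$ is a positive multiple of $x-z^-$, and that $|x-z^-|\geq9S$. Hence $y-x=t(x-z)+v$ with $t>0$ and $|v|\leq\sqrt\eta\,|y-x|$. It follows that $\psi(z)\geq t\|x-z\|-\|v\|\geq\|y-x\|-2\|v\|$.

\smallskip
\noindent\emph{Step 3: two consequences of planarity.}
With the same notation, we prove:
\begin{enumerate}
\item[(i)] $g(y)-g(x)\leq\psi(z)+C\delta$ for every $z\in A_i$;
\item[(ii)] either $D(x,y)\leq C\delta$, or $z^-\in A_j$.
\end{enumerate}

For (i), we may assume that $i$ is not merged. By (\ref{eq:exit}), it suffices to find an exit $w$ of $i$ with $\psi(w)\leq\psi(z)+C\delta$. If $y\in L(x,w)$ for some exit $w$ of $i$, then
\[
\psi(w)\leq-\|y-x\|+C\delta\leq\psi(z)+C\delta.
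\]
Otherwise both convex sets $L(x,w)$ contain $x$ and not $y$, so they miss the segment $[y,z^+]$. This segment therefore misses $K_i$. Since $y\in V_i$, we get $z^+\notin A_i$. By the monotonicity in Step 2, the minimum of $\psi$ on $A_i$ is then attained at an endpoint of $A_i$, which is an exit.

For (ii), suppose first that $x\in L(y,w)$ for some exit $w$ of $j$. By (\ref{eq:inside}), this is the case if $j$ is merged. Exchanging $i$ and $j$ in (\ref{eq:exit}) gives
\[
g(y)-g(x)\geq\psi(w)-C\delta\geq\|y-x\|-C\delta,
\]
so $D(x,y)\leq C\delta$. Otherwise, by convexity again, the segment $[x,z^-]$ misses $K_j$. Since $x\in U_j$, we get $z^-\in A_j$.

\smallskip
\noindent\emph{Step 4: summation.}
Choose a set $\mathcal N\subset\mathcal C$ of at most $C/\sqrt\eta$ points which meets every closed arc of $\mathcal C$ of length $\sqrt\eta\,S$. Write $A^{(l)}=A_i$ when $y_l=x_i$. For $z\in\mathcal N$ put
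\[
\phi_l(z)=\|y_{l+1}-z\|-\|y_l-z\|-g(y_{l+1})+g(y_l).
\]
Apply Steps 2 and 3 with $x=y_l$ and $y=y_{l+1}$. By (ii), either $D_l\leq C\delta$, or $z^-\in A^{(l+1)}$. In the second case, one of the following occurs.
\begin{itemize}
\item An endpoint $w$ of $A^{(l+1)}$ is within distance $\sqrt\eta\,S$ of $z^-$. Since $g(y)-g(x)\geq\psi(w)-C\delta$, we get $D_l\leq C\sqrt\eta\,s+C\delta$ from (\ref{eq:near}).
\item Some $z\in\mathcal N\cap A^{(l)}$ is within distance $\sqrt\eta\,S$ of $z^-$. Then (\ref{eq:near}) gives $D_l\leq\phi_l(z)+C\sqrt\eta\,s+C\delta$.
\item The set $A^{(l+1)}\setminus A^{(l)}$ meets $\mathcal N$. By (\ref{eq:nested}), this happens for at most $|\mathcal N|$ values of $l$. For these we use $D_l\leq Cs$.
\end{itemize}
Consequently
\begin{equation}\label{eq:sum}
\sum_lD_l\leq Ck(\sqrt\eta\,s+\delta)+C|\mathcal N|s+\sum_{z\in\mathcal N}\ \sum_{l:\,z\in A^{(l)}}\max(\phi_l(z),0).
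\end{equation}
Fix $z\in\mathcal N$. By (\ref{eq:nested}), the inner sum is either empty or runs over an interval $m\leq l<k$. On this interval $\phi_l(z)\geq-C\delta$ by (i). The terms $\phi_l(z)$ telescope:
\[
\sum_{l=m}^{k-1}\phi_l(z)\leq\|x_b-y_m\|-g(x_b)+g(y_m)\leq D(y_m,x_b)+C\delta\leq\eta S+C\delta.
\]
So each inner sum in (\ref{eq:sum}) is at most $\eta S+Ck\delta$, and
\[
\sum_lD_l\leq C\sqrt\eta\,(ks+S)+\frac{C}{\sqrt\eta}(s+k\delta).
\]
By (\ref{eq:k}), $S\leq ks/c_1$ and $s+k\delta\leq CS^{-1/10}ks$. The lemma follows.
\end{proof}

We now use Lemma \ref{lem:key} a bounded number of times, to turn a small lead along the interface into a linear one.

\begin{lem}\label{lem:amplify}
There is $c_2>0$ such that the following holds for all large $R$ and every accelerated competition. If $\Lambda(x_i)\geq R^{1/10}$ for all $i\in[a_R,b_R]$, then $\Lambda(x_{b_R})\geq c_2R/20$.
\end{lem}
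\begin{proof}
Put $c_0=\kappa\alpha/8$ and $c_2=c_0c_1\leq1$. We prove by induction on $n$ that there is $\eta_n>0$ such that, for large $R$, every $(S,\eta_n)$-arc $[a,b]$ with $S\leq R^{(5/4)^n/10}$ satisfies $\Lambda(x_b)\geq c_2S$. By Lemma \ref{lem:top}, the case $n=11$ gives the result.

For $S\leq R^{1/10}$ the assertion follows from the hypothesis, and this covers $n=0$. Let $n\geq1$ and $S>R^{1/10}$. Choose $\eta_n$ so small that $\theta=3C_0\sqrt{\eta_n}$ satisfies
\[
\theta<\min(\eta_{n-1}/2,\ c_2/2,\ \alpha/10).
\]
Subdivide the arc as above. We claim that there is $j\leq k/3$ such that
\begin{equation}\label{eq:max}
D_j+\dots+D_{j+m-1}\leq\theta ms\qquad\text{for all }1\leq m\leq k-j.
\end{equation}
Indeed, proceeding from left to right, we can cover the indices $j$ for which (\ref{eq:max}) fails by disjoint intervals on which the average of $D_l$ exceeds $\theta s$. By Lemma \ref{lem:key}, these intervals contain at most $k/3$ indices in all.

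Put $m_0=\lfloor S^{1/10}\rfloor$ and $S'=m_0s$. Then $R^{1/20}\leq S'\leq S^{4/5}$, and $m_0+1\leq k/10$ by (\ref{eq:k}). Let us check that the part of the arc from $y_j$ to $y_{j+m_0}$ is an $(S',\eta_{n-1})$-arc. Each of its points $x_i$ lies within distance $S'$ of $y_j$, and satisfies
\[
D(x_i,y_{j+m_0})\leq Cs+\theta S'\leq2\theta S'.
\]
Moreover,
\begin{align*}
T(y_j,y_{j+m_0})&\geq g(y_{j+m_0})-g(y_j)\\
&=\sum_{l=j}^{j+m_0-1}\bigl(T(y_l,y_{l+1})-D_l\bigr)\geq(0.9\,\alpha-\theta)S'\geq0.8\,\alpha S'.
\end{align*}
By (\ref{eq:T}), this gives $|y_{j+m_0}-y_j|\geq c_1S'$. The induction hypothesis now yields $\Lambda(y_{j+m_0})\geq c_2m_0s$.

From here we apply Lemma \ref{lem:lead} to the successive steps. By (\ref{eq:h}), each step but the last has $h(y_l,y_{l+1})\geq4c_0s$. Suppose that the lemma has been applied as far as $y_{j+m}$, where $m_0\leq m<k-j$. Then, by (\ref{eq:max}),
\begin{align*}
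\Lambda(y_{j+m})-D_{j+m}&\geq c_2m_0s+4c_0(m-m_0)s-\theta(m+1)s\\
&\geq(c_2-2\theta)ms>0,
\end{align*}
so it applies to the next step as well. Taking $m=k-j-1$ in the first line, we conclude that
\[
\Lambda(x_b)\geq4c_0(k-j-1-m_0)s-\theta ks\geq c_0ks\geq c_2S.\qedhere
\]
\end{proof}

\medskip
\noindent{\bf End of the proof of Theorem \ref{thm:main}}

Let $\Coex$ be the set of environments in which there is coexistence, and suppose that $p=P(\Coex)>0$. Choose a finite set of edges $E_0$, containing those incident to $0$ or $o'$, and an event $H$ depending only on $(\xi_e)_{e\in E_0}$, such that $P(H\triangle\Coex)\leq p/10$. For a large integer $R$, construct $\tilde\xi$ as in Lemma \ref{lem:shift}, with
\[
\eps=R^{-7/8},\qquad N=\lfloor R^{17/10}\rfloor,\qquad E_1=\{e\subset B(MR):e\notin E_0\}.
\]
Then $\eps\sqrt N\to0$ as $R\to\infty$.

Let $W_R\subset\Coex$ be the event that there is coexistence and that $B(MR)$ contains at most $N/4$ fast vertices. Since $5/3<17/10$, Lemma \ref{lem:thin} gives $P(\Coex\setminus W_R)\to0$. Since $\xi$ and $\tilde\xi$ agree on $E_0$, we have $\xi\in H$ if and only if $\tilde\xi\in H$. By Lemma \ref{lem:shift}, it follows that
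\begin{align}
P(\xi\in\Coex,\ \tilde\xi\in W_R)
&\geq P(H)-P(H\setminus\Coex)-P(\tilde\xi\in H\setminus W_R)\notag\\
&\geq 7p/10-o(1).\label{eq:both}
\end{align}

Next we estimate the time saved by the shift. The derivative of $F_2$ is positive almost everywhere: the set where it vanishes is mapped by $F_2$ to a Lebesgue null set, and $\nu_2$ is absolutely continuous. Hence there is $c_3>0$ such that, for small $\eps$, the variable
\[
\sigma_e=F_2(\xi_e)-F_2(\xi_e-\eps)\geq0
\]
is less than $c_3\eps$ with probability at most $10^{-3}$. By Lemma \ref{lem:paths}, with probability tending to $1$, every self-avoiding path $\pi$ from $o'$ with at least $R/10$ edges satisfies
\begin{equation}\label{eq:gain}
\sum_{e\in\pi\setminus E_0}\sigma_e\geq c_3\eps R/30\geq R^{1/10}.
\end{equation}

By (\ref{eq:both}), we can therefore fix $R$ and $\xi$ such that $\xi\in\Coex$, $\tilde\xi\in W_R$, (\ref{eq:gain}) holds, and $R$ exceeds all the thresholds that the preceding lemmas require for the environment $\xi$. Below, $T,g,h,\mathcal T$ and $I$ refer to $\xi$. Let $f$ and $\tilde f$ be the infection times in the original and in the accelerated competition, and let $\tilde\Lambda=g-\tilde f$. Since $\tilde\xi\in W_R$, every edge of $E_1$ activated by a fast vertex in the accelerated competition has been shifted.

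As $\xi\in\Coex$, K\"onig's lemma provides an infinite path $o'=\gamma_0,\gamma_1,\dots$ along which the fast type is transmitted in the original competition. On this path $f<g$. We claim that, as long as $\gamma_0,\dots,\gamma_n$ lie in $B(MR)$,
\begin{equation}\label{eq:ahead}
\tilde f(\gamma_n)\leq f(\gamma_n)-\sum_{e\in\gamma[0,n]\setminus E_0}\sigma_e.
\end{equation}
This is clear for $n=0$. If it holds for $n$, then $\tilde\Lambda(\gamma_n)>0$, so $\gamma_n$ is fast in the accelerated competition. Let $e=\{\gamma_n,\gamma_{n+1}\}$, with $\gamma_{n+1}\in B(MR)$. In that competition, either $\gamma_{n+1}$ is infected no later than $\gamma_n$, or $e$ is activated by $\gamma_n$, in which case it is shifted unless $e\in E_0$. Since $f(\gamma_{n+1})=f(\gamma_n)+F_2(\xi_e)$, both cases give (\ref{eq:ahead}) for $n+1$.

Now let $i\in[a_R,b_R]$. By (\ref{eq:inside}), $o'$ lies on or inside $Z_i$, so $\gamma$ meets $Z_i$. Let $\gamma_n$ be its first vertex on $Z_i$. By Lemma \ref{lem:top}, $\gamma_0,\dots,\gamma_n$ lie in $B(MR)$. The vertex $\gamma_n$ lies on the geodesic from $0$ to an endpoint of $e_i$, and we mark that endpoint. Then $D(\gamma_n,x_i)=0$, and Lemma \ref{lem:lead} gives
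\[
\tilde\Lambda(x_i)\geq\tilde\Lambda(\gamma_n)+h(\gamma_n,x_i).
\]
If $n\geq R/10$, the first term is at least $R^{1/10}$, by (\ref{eq:ahead}) and (\ref{eq:gain}). If $n<R/10$, then $|x_i-\gamma_n|\geq R/2$, and the second term is at least $R^{1/10}$ by (\ref{eq:h}).

Thus Lemma \ref{lem:amplify} applies, and $\tilde\Lambda(x_{b_R})\geq c_2R/20$. By Lemma \ref{lem:escape}, only finitely many vertices are slow in the accelerated competition. This contradicts $\tilde\xi\in W_R\subset\Coex$, and the theorem is proved.\qed

\section{Remarks and questions}

\begin{itemize}
\item (Higher dimensions) Lemmas \ref{lem:lead}, \ref{lem:escape} and \ref{lem:shift} hold on $\Z^d$ with the same proofs. Planarity is used to show that the fast type has far fewer than $R^2$ vertices in $B(R)$, and throughout the study of the interface. Is there a substitute for either step when $d\geq3$?

\item (Other distributions) Strictness of the inequality $F_2<F_1$ is used only to obtain (\ref{eq:h}). Absolute continuity is used only to exclude ties and to obtain (\ref{eq:gain}). Does Theorem \ref{thm:main} hold for any two distinct, stochastically ordered distributions without atoms?

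\item (Size of the losing type) The approximation of $\Coex$ by a local event makes the proof non-quantitative. How fast does the probability that both types reach distance $R$ tend to zero?

\item (Cayley graphs) On which Cayley graphs can infections of different speeds coexist? In view of \cite{BT}, it is natural to ask how this property is related to the existence of bi-infinite geodesics.
\end{itemize}

\end{document}
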